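\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\hm}{\widehat{\mu}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Self-similar measures beyond finite type]{Self-similar measures beyond finite type -- A phase transition at rank four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An iterated function system made up of maps $(x+a)/m$, with integer digits $a$ and integer bases $m$, is of finite type when the bases are powers of one number. We study what happens when they are not. If each base has a full set of digits, the answer is governed by the rank $k$ of the multiplicative group generated by the bases.

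If $k\le 3$, the self-similar measure has dimension less than one for almost every choice of probabilities, although for $k=2,3$ its Fourier transform tends to zero. If $k\ge 4$, it is absolutely continuous, with density in $L^2$, for a non-empty open set of probabilities, although the random walk entropy never exceeds the Lyapunov exponent. We also prove, for a wider class of systems, that Hausdorff dimension one forces $L^q$-dimension one for $1<q\le (k+1)/(k-1)$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The finite type condition of Ngai and Wang \cite{NW} makes it possible to analyze an overlapping self-similar measure by means of finitely many matrices. Feng \cite{F} did this for equicontractive iterated function systems (IFS), and Hare, Hare and Simms \cite{HHS} removed the assumption that the contraction factors are equal. These measures have interesting local dimensions because, as a rule, they have dimension less than one, however heavily the pieces overlap. The phenomenon goes back to the work of Erd\H{o}s \cite{E} and Garsia \cite{G} on Bernoulli convolutions with Pisot parameter; see also \cite{LNR}. It is observed in \cite{HHS} that finite type forces the contraction factors to be logarithmically commensurable. Here we ask whether the phenomenon survives without commensurability.

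The first systems to consider have contraction factors $1/m$, for several integers $m$, and rational translations. Barral and Feng \cite{BF} showed that they satisfy the asymptotically weak separation condition. However, the general theory does not say whether their self-similar measures are singular. Every self-similar measure on the line has dimension $\min(1,h/\chi)$, where $h$ is the random walk entropy and $\chi$ is the Lyapunov exponent \cite{H,KK2,O1}. For these systems $h\le\chi$ always, and the difficulty is to decide whether equality holds. The argument of Erd\H{o}s is not available, since the Fourier transform tends to zero once two contraction factors are incommensurable \cite{LS}. Nor are the known criteria for absolute continuity, which hold for almost all contraction factors \cite{SSS} or require $h/\chi$ to be large \cite{KK1}. We show that both behaviours occur, and we find the exact threshold between them.

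\begin{theorem}\label{thm:main}
Let $\B$ be a non-empty finite set of integers $m\ge2$, and for each $m\in\B$ let $D_m\supseteq\{0,\dots,m-1\}$ be a finite set of integers. Consider the self-similar measures $\mu$ of the IFS
\[
\{x\mapsto (x+a)/m : m\in\B,\ a\in D_m\}.
\]
Let $k$ be the rank of the multiplicative group generated by $\B$.
\begin{enumerate}
\item If $k\le3$, then $\dim\mu<1$ for all positive probability vectors outside a relatively closed set of Lebesgue measure zero.
\item If $k\ge4$, then $\mu$ is absolutely continuous, with density in $L^2$, for a non-empty open set of positive probability vectors.
\end{enumerate}
\end{theorem}

The case $k=1$ is the case of finite type. To illustrate the others, build a random number digit by digit, choosing the base of each digit at random. Let the binary digits have a small non-zero bias and let all other digits be fair. If the bases are $2,3,5$, the law of this number is singular. If the bases are $2,3,5,7$, it is absolutely continuous.

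Earlier singular examples with unequal contraction factors were obtained by Neunh\"auserer \cite{N}, for specially chosen algebraic parameters. In the equicontractive case, the relation between maximal entropy and absolute continuity was studied by Streck \cite{St}. Also in that case, the Erd\H{o}s--Garsia phenomenon has recently been extended to quartic Salem numbers \cite{O2,CFMZ1,CFMZ2}.

Our results are suggested by an analogy. The products $U_t=m_1\cdots m_t$ of the random bases form a directed walk in a lattice of rank $k$. When $D_m=\{0,\dots,m-1\}$, the approximate density of $\mu$ at $x$ is an average, over this walk, of products of weights read off from the numbers $U_tx \bmod 1$. This is the partition function of a directed polymer in $k-1$ space dimensions. For independent environments, small disorder has little effect in three or more space dimensions \cite{IS,Bo}, while any disorder lowers the free energy in dimensions one \cite{CV} and two \cite{La}. Our environment is a function of a single real number and is far from independent, so none of those theorems applies. We do borrow two ideas from that subject. One is the second moment method of \cite{Bo}. The other is the comparison of a rare event with the volume of a diffusive tube, which lies behind the exponent $1+2/(k-1)$ in the work of Junk and Lacoin \cite{JL}. Divisibility takes the place of independence.

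Here is the plan. Section \ref{sec:basic} contains the definitions and some facts about the walk $U_t$. In Section \ref{sec:moments} we show that a measure of dimension one has nearly minimal moment sums up to the exponent $(k+1)/(k-1)$. This exponent is at least $2$ exactly when $k\le3$. In Section \ref{sec:low} we attach a constant to $\mu$, and prove that the second moments are too large when $k\le 3$ and this constant is not zero. That gives the first part of Theorem \ref{thm:main}. The second part is proved in Section \ref{sec:high}, and Section \ref{sec:examples} is devoted to examples.

\section{Basic Definitions and Notation}\label{sec:basic}

Throughout, $c$ and $C$ are positive constants that may change from line to line. We write $e(x)=e^{2\pi ix}$ and $\hm(\xi)=\int e(\xi x)\,d\mu(x)$. Lebesgue measure is denoted $|E|$, Shannon entropy is denoted $H$, and $\E[X;\mathcal A]$ means $\E[X1_{\mathcal A}]$.

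\subsection{Iterated function systems and rank}

An IFS is a finite family of maps $S_j(x)=r_jx+d_j$ with $0<|r_j|<1$. Its attractor is denoted $K$. Given probabilities $p_j$, the self-similar measure is the probability measure with $\mu=\sum_jp_j\,\mu\circ S_j^{-1}$. For a word $\sigma$, we let $S_\sigma$ be the corresponding composition and $r_\sigma$ its contraction factor. The local dimension of $\mu$ exists and is constant $\mu$-almost everywhere \cite{FH}. This constant, $\dim\mu$, is the Hausdorff dimension of $\mu$, and it satisfies the standard bound
\begin{equation}\label{eq:simdim}
\dim\mu\le\frac{\sum_jp_j\log p_j}{\sum_jp_j\log|r_j|}.
\end{equation}

\begin{definition}
The \textbf{rank} of an IFS is the rank of the multiplicative group generated by the numbers $|r_j|$. The IFS is \textbf{ratio separated} if there is $c>0$ such that $|S_\sigma(0)-S_\tau(0)|\ge c|r_\sigma|$ whenever $r_\sigma=r_\tau$ and $S_\sigma\ne S_\tau$.
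\end{definition}

\begin{example}\label{ex:pisot}
Let $S_j(x)=(x+a_j)/\theta_j$, where $a_j,\theta_j$ are algebraic integers in a number field $F\subset\mathbb R$ and $|\theta_j|>1$. Assume that every other embedding of $F$ takes each $\theta_j$ into the open unit disc. Then $S_\sigma(0)/r_\sigma$ is an algebraic integer whose images under the other embeddings are uniformly bounded. Taking norms of differences, as in Garsia's separation lemma, shows that the IFS is ratio separated. The case $F=\mathbb Q$ includes the systems of Theorem \ref{thm:main}.
\end{example}

In a ratio separated IFS, at most $C/|r|$ distinct maps $S_\sigma$ have $r_\sigma=r$. Words of length $n$ have only polynomially many contraction factors. So a random word $\sigma$ of length $n$ satisfies $H(S_\sigma)\le n\chi+O(\log n)$, where $\chi=-\sum_jp_j\log|r_j|$. This is the inequality $h\le\chi$ mentioned in the introduction.

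\subsection{Integer systems and masks}

\begin{definition}
An \textbf{integer system} is an IFS of the form $\{(x+a)/m: m\in\B,\ a\in D_m\}$, where $\B$ is a finite set of integers $m\ge2$, called \textbf{bases}, and each $D_m\subset\Z$ is finite. We write the probability of the map $(x+a)/m$ as $q_m\nu_m(a)$, where $q_m>0$ and the \textbf{digit law} $\nu_m$ is a probability vector on $D_m$, possibly with zero entries. The \textbf{masks} are
\[
\phi_m(y)=\sum_{a\in D_m}\nu_m(a)e(ay).
\]
The digit laws are \textbf{aperiodic} if $|\phi_m(y)|<1$ for all $m$ and all $y\notin\Z$.
\end{definition}

Aperiodicity holds if each $\nu_m$ charges two consecutive integers. We call the digit laws \emph{uniform} if each $\nu_m$ is uniform on $\{0,\dots,m-1\}$. In that case the masks are denoted $\phi^0_m$, and $\mu$ is Lebesgue measure on $[0,1]$.

\begin{notation}
Let $M$ be the product of the bases, $\mathcal P$ the set of primes dividing $M$, and $P=\#\mathcal P$. For a prime $\ell$, we write $\ord_\ell$ for the $\ell$-adic valuation, with $\ord_\ell0=\infty$. Let $\Gamma\cong\Z^k$ be the multiplicative group generated by $\B$, and put
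\[
\Gamma_+=\Gamma\cap\Z,\qquad \|v\|=\max_{\ell\in\mathcal P}|\ord_\ell v|\quad (v\in\Gamma).
\]
Fix a positive lower bound $\kappa$ for the $q_m$, and set
\[
\lambda=\lceil\log_2M\rceil,\qquad b=2+\lceil6\lambda/\kappa\rceil .
\]
Let $m_1,m_2,\dots$ be independent random bases with law $(q_m)$. Put $U_0=1$ and
\[
U_t=m_1\cdots m_t,\qquad \Pi_t(\xi)=\prod_{s=1}^t\phi_{m_s}(\xi/U_s),\qquad G(u)=\sum_{t\ge0}\Prob(U_t=u).
\]
As $U_t$ is strictly increasing, $G(u)$ is the probability that the walk visits $u$. Finally, for integers $n\ne0$ let
\[
g(n)=\sum_{m\in\B,\ m\nmid n}q_m\phi_m(n/m)\hm(n/m).
\]
\end{notation}

\begin{lemma}
For every integer $n\ne0$ and every almost surely finite stopping time $\tau\ge1$,
\begin{align}
\hm(n)&=\sum_{u\in\Gamma_+,\ u\mid n}G(u)g(n/u),\label{eq:renewal}\\
g(n)&=\E\left[\Pi_\tau(n)\hm(n/U_\tau);\ m_1\nmid n\right].\label{eq:stop}
\end{align}
\end{lemma}

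\begin{proof}
Self-similarity says that $\hm(\xi)=\sum_mq_m\phi_m(\xi/m)\hm(\xi/m)$. Hence $\Pi_t(\xi)\hm(\xi/U_t)$ is a bounded martingale, and optional stopping gives \eqref{eq:stop}. The masks equal $1$ on $\Z$, so $\hm(n)=g(n)+\sum_{m\mid n}q_m\hm(n/m)$. Iterating this finitely many times gives \eqref{eq:renewal}.
\end{proof}

\subsection{The walk of the bases}

The following estimates are of a standard kind. Their constants depend only on $\B$ and $\kappa$.

\begin{lemma}\label{lem:green}
\begin{enumerate}
\item If $u,w\in\Gamma$, $t=\log u\ge2$ and $\|w\|\le\sqrt t$, then
\[
G(u)\le Ct^{(1-k)/2}\log t,\qquad |G(uw)-G(u)|\le C\|w\|\,t^{-k/2}\log t.
\]
\item If $k\ge4$, then $\sum_uG(u)^2\le C$.
\item For all large $t$ there is a set $\mathcal U_t\subset\Gamma_+$ with $\sum_{u\in\mathcal U_t}G(u)^2\ge ct^{(3-k)/2}$, such that every $u\in\mathcal U_t$ satisfies
\[
t\le\log u<2t,\qquad \min_{\ell\in\mathcal P}\ord_\ell u\ge ct,\qquad G(u)\ge ct^{(1-k)/2}.
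\]
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\Gamma$ with $\Z^k$, so that $\log$ and $\ord_\ell$ are linear functionals. Note that $\chi=\sum_mq_m\log m$.

(1) We may assume $t$ is large. Let $V_s$ be the walk run in continuous time at rate one, so that $G(u)=\int_0^\infty\Prob(V_s=u)\,ds$. The characteristic function of $V_s$ is $\exp(s\sum_mq_m(e(\langle\theta,m\rangle)-1))$. Since the bases generate $\Z^k$, its modulus is at most $e^{-cs|\theta|^2}$ on $[-\frac12,\frac12]^k$. Fourier inversion gives
\[
\Prob(V_s=u)\le Cs^{-k/2},\qquad|\Prob(V_s=uw)-\Prob(V_s=u)|\le C\|w\|s^{-(k+1)/2}.
\]
Integrating over $|\chi s-t|\le\sqrt t\log t$ produces the stated bounds. For the remaining $s$, either of the events $V_s=u$ and $V_s=uw$ implies $|\log V_s-\chi s|\ge x$, where $x=|\chi s-t|/2$. By Bernstein's inequality this has probability at most $2\exp(-cx^2/(s+x))$. The integral of this bound over the remaining $s$ decays faster than any power of $t$.

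(2) We have $\sum_uG(u)^2=\sum_s\E\, G(U_s)$ and $U_s\ge2^s$. Now apply (1).

(3) Consider the integers $s$ with $\frac54t\le\chi s\le\frac74t$. By Chebyshev's inequality, with probability at least $1/2$ the point $U_s\in\Z^k$ is within $C\sqrt t$ of its mean. These means lie on a segment of length at most $Ct$. So there is a set of at most $Ct^{(k+1)/2}$ lattice points, all with the first two required properties, on which $G$ has sum at least $ct$. Discard the points with $G(u)<c't^{(1-k)/2}$. If $c'$ is small, at least half of the sum remains, and the remaining points form $\mathcal U_t$.
\end{proof}

\subsection{Paths and jumps}

\begin{definition}
A \textbf{path} is a sequence of bases $m_1,m_2,\dots$ together with rational \textbf{states} $y_0,y_1,\ldots\in(-\frac12,\frac12]$ such that $c_t=m_ty_t-y_{t-1}$ is an integer for each $t\ge1$. Step $t$ is a \textbf{jump} if $c_t\ne0$.
\end{definition}

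Given $y_{t-1}$ and $m_t$, there are $m_t$ choices of $y_t$. One of them is $y_{t-1}/m_t$ and the others are jumps. We always have $|c_t|\le(m_t+1)/2<m_t$, and at a jump $|y_t|\ge1/(2m_t)$. The next lemma is the only arithmetic that we need.

\begin{lemma}\label{lem:jump}
If step $s+1$ of a path is a jump and $t>s$, then $(U_t/U_s)y_t=y_s+a$, where $a$ is an integer with $\ord_\ell a<\lambda(t-s)$ for every prime $\ell$.
\end{lemma}

\begin{proof}
We have $a=\sum_{i=s+1}^tc_iU_{i-1}/U_s$. Thus $a\equiv c_{s+1}\not\equiv0 \pmod{m_{s+1}}$, and $0<|a|<U_t/U_s\le2^{\lambda(t-s)}$.
\end{proof}

Given the bases, the \emph{path of an integer} $n$ is defined by
\[
n/U_t=n_t+y_t,\qquad n_t\in\Z,\quad y_t\in(-\tfrac12,\tfrac12].
\]
It starts at $y_0=0$, and its first step is a jump exactly when $m_1\nmid n$. We let $J_t(n)$ be the number of jumps among its first $t$ steps.

\section{Dimension and Moment Sums}\label{sec:moments}

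In this section the IFS need only be ratio separated. Let $\mathcal D_n$ be the set of dyadic intervals of length $2^{-n}$.

\begin{theorem}\label{thm:weak}
Let $\mu$ be a self-similar measure of a ratio separated IFS of rank $k$, and suppose $\dim\mu=1$. There is a constant $C$ such that
\[
\mu(E)^{(k+1)/2}\le Cn^C|E|
\]
for every $n\ge2$ and every finite union $E$ of intervals from $\mathcal D_n$.
\end{theorem}

\begin{proof}
The idea is to apply \eqref{eq:simdim} to the IFS obtained by waiting for a visit to $E$. Assume $\mu(E)>0$. Choose $n'\le Cn$ so that $|r_\tau|\le2^{-n}$ for all words $\tau$ of length $n'$, and call these words blocks. A block $\tau$ is \emph{marked} if $S_\tau(K)$ meets $E$. The marked blocks have total probability $\beta\ge\mu(E)$.

Draw independent blocks until the first marked one, $\tau$, and let $\sigma$ be the concatenation of the blocks before it. We claim that
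\begin{equation}\label{eq:induced}
\E\log\frac1{|r_\sigma r_\tau|}\le H(S_{\sigma\tau})\le H(S_\sigma)+H(S_\tau).
\end{equation}
Only the first inequality needs proof. Let $\omega_N$ be the word $\sigma\tau$, cut off after $N$ blocks. Then $\mu$ is a self-similar measure of the finite IFS formed by the distinct values of $S_{\omega_N}$. Hence $\E\log(1/|r_{\omega_N}|)\le H(S_{\omega_N})$, by \eqref{eq:simdim}. Let $W_N$ be $\omega_N$ if none of the first $N$ blocks is marked, and the empty word otherwise. Then $S_{\omega_N}$ is a function of $S_{\sigma\tau}$ and $W_N$. Also $H(W_N)\to0$, because $W_N$ is non-empty with probability $(1-\beta)^N$ and has at most $C^{Nn}$ values. Letting $N\to\infty$ proves the claim.

By ratio separation, once $r_\sigma$ is known there are at most $C/|r_\sigma|$ possibilities for $S_\sigma$. The point $S_\tau(0)$ is within $C2^{-n}$ of $E$, and $|r_\tau|\le 2^{-n}$. So once $r_\tau$ is known there are at most $C|E|/|r_\tau|$ possibilities for $S_\tau$. Moreover, $r_\tau$ takes at most $Cn^k$ values. Substituting these bounds in \eqref{eq:induced} and cancelling the expectations gives
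\begin{equation}\label{eq:entropy}
0\le H(|r_\sigma|)+\log|E|+C\log n.
\end{equation}

It remains to prove that $H(|r_\sigma|)\le\frac{k+1}2\log(1/\beta)+C\log n$. This is clear if $\beta=1$. Otherwise, identify the group generated by the $|r_j|$ with $\Z^k$. Then $|r_\sigma|$ becomes a sum $Y=(Y_1,\dots,Y_k)$ of $Q$ independent, identically distributed vectors of size at most $Cn$, where $Q$ is independent of the vectors and $\E Q\le1/\beta$. The common mean $(z_1,\dots,z_k)$ of the vectors is not zero, as the maps are contractions. We may assume that $|z_1|$ is the largest of the $|z_i|$. For $i\ge2$, the variable $Y_i-(z_i/z_1)Y_1$ is a sum of $Q$ independent centred terms of size at most $Cn$. Therefore
\[
\E|Y_1|\le Cn/\beta,\qquad \E\left|Y_i-\lfloor(z_i/z_1)Y_1\rfloor\right|\le Cn/\sqrt\beta\quad(2\le i\le k).
\]
These $k$ integer variables determine $Y$. An integer variable $X$ with $\E|X|\le x$, where $x\ge1$, has $H(X)\le\log x+C$. Adding the $k$ entropies gives the required bound, and \eqref{eq:entropy} completes the proof.
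\end{proof}

\begin{corollary}\label{cor:moments}
Under the hypotheses of Theorem \ref{thm:weak}, the following hold.
\begin{enumerate}
\item The lower local dimension of $\mu$ is at least $2/(k+1)$ at every point.
\item If $q>1$ and $(k-1)q\le k+1$, then $\sum_{I\in\mathcal D_n}\mu(I)^q\le Cn^C2^{-n(q-1)}$. In particular, $\mu$ has $L^q$-dimension one.
\item If $k\le3$, then $\sum_{j\in\Z,\,|j|\le2^n}|\hm(j)|^2\le Cn^C$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $E$ to be a union of three adjacent intervals.

In (2) we have $q/(q-1)\ge(k+1)/2$, and hence $\mu(E)^q\le Cn^C|E|^{q-1}$. For $0\le i<n$, let $E_i$ be the union of the $I\in\mathcal D_n$ with $2^i<2^n\mu(I)\le2^{i+1}$. As $\mu(E_i)\ge2^i|E_i|$, we get $2^{iq}|E_i|\le Cn^C$. Thus
\[
2^{-n}\sum_I(2^n\mu(I))^q\le1+\sum_i2^{(i+1)q}|E_i|\le Cn^C.
\]

For (3), let $f$ be the convolution of $\mu$ with the uniform density on $[0,2^{-n-1}]$. Part (2) with $q=2$ gives $\|f\|_2^2\le Cn^C$. Since $f$ is supported in a fixed bounded interval, $\sum_j|\widehat f(j)|^2\le C\|f\|_2^2$. Finally, $|\widehat f(j)|\ge\frac2\pi|\hm(j)|$ for $|j|\le2^n$.
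\end{proof}

\section{Measures of Rank at Most Three}\label{sec:low}

From now on $\mu$ is a self-similar measure of an integer system.

\subsection{The Erd\H{o}s constant}

We first show that $g(n)$ is very small when $n$ is divisible by a high power of a prime in $\mathcal P$. As in arguments of Erd\H{o}s--Kahane type, this is a matter of counting jumps.

\begin{lemma}\label{lem:absorb}
Let $k\ge2$ and $0<\rho<1$. If $n\ne 0$ and $L\ge1$ are integers and $\ord_\ell n\ge L$ for some $\ell\in\mathcal P$, then
\[
\E\left[\rho^{J_L(n)};\ m_1\nmid n\right]\le C\exp(-c\log^2L).
\]
The constants depend only on $\B$, $\kappa$ and $\rho$.
\end{lemma}

\begin{proof}
Let $t$ be a large integer with $3bt\le L$. Condition on $m_1,\dots,m_t$, with $m_1\nmid n$. We claim that, with conditional probability at least $1-Ct^{-1/4}$, the path of $n$ has at least $c\log t$ jumps in the window $(t,3bt]$. Granting this, the conditional expectation of $\rho^{J_{3bt}(n)-J_t(n)}$ is at most $t^{-c}$. For large $L$ there are at least $c\log L$ consecutive windows of this form between $\sqrt L$ and $L$. Each contributes a factor $L^{-c}$, and the lemma follows.

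To prove the claim, put $\theta=1/(8P)$. By Hoeffding's inequality, outside an event of probability at most $C/t$ we have
\begin{equation}\label{eq:regular}
\ord_\ell(U_{s'}/U_s)\ge\kappa(s'-s)/2
\end{equation}
for all $\ell\in\mathcal P$ and all $t\le s<s'\le3bt$ with $s'-s\ge t^{\theta/2}$. Whenever \eqref{eq:regular} holds, so does the following statement.

\smallskip
$(*)$ \emph{Suppose step $s+1$ is a jump and $\ord_\ell n_s\ge\lambda d$, where $\ell\in\mathcal P$ and $d\ge t^{\theta/2}$ is an integer with $t\le s+d$ and $s+bd\le3bt$. Then there is a jump in $(s+d,s+bd]$.}
\smallskip

Indeed, Lemma \ref{lem:jump} gives $n_s=(U_{s+d}/U_s)n_{s+d}+a$ with $\ord_\ell a<\lambda d$. Hence $\ord_\ell n_{s+d}<\lambda d$. If there were no jump in $(s+d,s+bd]$, then $U_{s+bd}/U_{s+d}$ would divide $n_{s+d}$. This contradicts \eqref{eq:regular}, since $\kappa(b-1)/2\ge\lambda$.

Applying $(*)$ with $s=0$ and $d=2t$ shows that there is a jump in $(2t,2bt]$. Let $\sigma_0=t$, and let $\sigma_1<\sigma_2<\cdots$ be the times of the jumps after $t$. These are stopping times. If there are fewer than $\log t$ jumps in $(t,3bt]$, then for some $i<\log t$ we have $\sigma_{i+1}\le2bt$ and $\sigma_{i+1}-\sigma_i\ge t/\log t$. Put $s=\sigma_{i+1}-1$, so that
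\[
n_{\sigma_i}=(U_s/U_{\sigma_i})\,n_s .
\]

Suppose that $\ord_\ell n_s<t^\theta$ for every $\ell\in\mathcal P$. An element of $\Gamma$ is determined by its valuations, so $U_s/U_{\sigma_i}$ belongs to a set of at most $Ct^{1/8}$ points that is determined by $n_{\sigma_i}$. Thus the walk restarted at time $\sigma_i$ visits a point $u$ of this set with $\log u\ge ct/\log t$. As $k\ge2$, Lemma \ref{lem:green}(1) gives $G(u)\le Ct^{-1/2}\log^2t$ for such $u$. Summing over the points and over $i<\log t$, we see that this case has probability at most $Ct^{-1/4}$.

In the remaining case $\ord_\ell n_s\ge t^\theta$ for some $\ell\in\mathcal P$. Then $(*)$ applies to every $d=b^j\lceil t^{\theta/2}\rceil$, $j\ge 0$, with $d\le t^\theta/\lambda$. It produces jumps in at least $c\log t$ disjoint subintervals of the window, which proves the claim.
\end{proof}

If $k=1$ and $v\in\Gamma_+$ has large norm, then every base divides $v$. Consequently, in every rank and for every $\rho<1$, there is a function $\omega(L)=C\exp(-c\log^2(L+2))$ such that
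\begin{equation}\label{eq:omega0}
\E\left[\rho^{J_{\|v\|}(vN)};\ m_1\nmid vN\right]\le\omega(\|v\|)
\end{equation}
for all $v\in\Gamma_+$ and all integers $N\ge1$. Note that $\sum_v\omega(\|v\|)<\infty$.

If the digit laws are aperiodic, we can choose $\rho<1$ with $|\phi_m(y)|<\rho$ for $1/(2M)\le|y|\le1/2$. Then $|\Pi_t(n)|\le\rho^{J_t(n)}$. Together with \eqref{eq:stop}, this gives
\begin{equation}\label{eq:omega}
|g(vN)|\le\E\left[|\Pi_t(vN)|;\ m_1\nmid vN\right]\le\omega(\|v\|)\qquad\text{for }t\ge\max(1,\|v\|).
\end{equation}

\begin{definition}
Assume the digit laws are aperiodic. For positive integers $N$ coprime to $M$, put
\[
\gamma(N)=\sum_{v\in\Gamma_+}g(vN),\qquad\alpha(N)=\sum_{v\in\Gamma_+}|g(vN)|.
\]
We call $\gamma=\gamma(1)$ the \textbf{Erd\H{o}s constant} of $\mu$.
\end{definition}

When there is a single base $m$, we have $\gamma=\lim_j\hm(m^j)$, the limit that appears in the argument of Erd\H{o}s.

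\subsection{A non-zero constant implies dimension drop}

\begin{theorem}\label{thm:drop}
Suppose the integer system has rank $k\le3$ and the digit laws are aperiodic. If $\gamma\ne0$, then $\dim\mu<1$.
\end{theorem}

\begin{proof}
We will find enough large Fourier coefficients to violate Corollary \ref{cor:moments}(3). Let $T$ be a large integer and $L=\lfloor T^{1/10}\rfloor$. Let $\mathcal U$ be the union of the sets $\mathcal U_t$ of Lemma \ref{lem:green}(3), where $t$ runs over the powers of two in $[\sqrt T,T/2]$. As $k\le3$,
\begin{equation}\label{eq:U}
\sum_{u\in\mathcal U}G(u)^2\ge c\log T,\qquad\text{and}\qquad G(u)\ge c/T\ \text{ for }u\in\mathcal U.
\end{equation}
In this proof, $o(1)$ denotes a quantity tending to zero as $T\to\infty$, and $\eta$ denotes a quantity bounded by $C\exp(-c\log^2T)$. Both are uniform in all other variables. For instance, $\sum_{\|v\|>L}\omega(\|v\|)=\eta$. In the first two steps, $u\in\mathcal U$ and $N$ is a positive integer coprime to $M$.

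\smallskip
\noindent\textbf{Step 1: Multiplying by $u$.}
Let $w\in\Gamma$ with $\|w\|\le\lambda(\lambda+1)L$. Then $uw\in\Gamma_+$, and \eqref{eq:renewal} reads
\[
\hm(uwN)=\sum_{v\in\Gamma_+}G(uw/v)g(vN).
\]
For $\|v\|\le L$, Lemma \ref{lem:green} gives $|G(uw/v)/G(u)-1|\le CLT^{-1/4}\log T=o(1)$. For the other $v$ we use $0\le G\le1$ and \eqref{eq:omega}. Hence
\begin{equation}\label{eq:step1}
|\hm(uwN)-G(u)\gamma(N)|\le o(1)\,G(u)\alpha(N)+\eta .
\end{equation}

\smallskip
\noindent\textbf{Step 2: Adding one.}
Let $N'=1+uN$ and $t=(\lambda+1)L$. Since $\ord_\ell u\ge c\sqrt T$ for all $\ell\in\mathcal P$, the number $M^t$ divides $u$. Thus $N'$ is coprime to $M$, and $N'\equiv1\pmod{U_t}$ for every choice of bases. For $v\in\Gamma_+$, formula \eqref{eq:stop} therefore gives
\begin{align*}
g(vN')&=\E\left[\Pi_t(v)\,\hm(w+uwN);\ m_1\nmid v\right],\\
g(v)&=\E\left[\Pi_t(v)\,\hm(w);\ m_1\nmid v\right],
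\end{align*}
where $w=v/U_t$. Suppose $\|v\|\le L$. Then $v\le M^L$, so $0<w\le2^{-L}$, and also $\|w\|\le\lambda t$. As $\hm$ is Lipschitz, $\hm(w)=1+O(2^{-L})$ and $\hm(w+uwN)=\hm(uwN)+O(2^{-L})$. By \eqref{eq:step1} and \eqref{eq:omega},
\[
|g(vN')-g(v)G(u)\gamma(N)|\le\omega(\|v\|)\bigl(o(1)\,G(u)\alpha(N)+\eta\bigr).
\]
We sum this over $\|v\|\le L$, and use \eqref{eq:omega} and $|\gamma(N)|\le C$ for $\|v\|>L$. The result is
\begin{equation}\label{eq:step2}
\sum_{v\in\Gamma_+}|g(vN')-g(v)G(u)\gamma(N)|\le o(1)\,G(u)\alpha(N)+\eta .
\end{equation}

\smallskip
\noindent\textbf{Step 3: Iteration.}
Let $s=\lfloor\log T/\sqrt{\log\log T}\rfloor$. Given $u_1,\dots,u_s\in\mathcal U$, define $N_0=1$ and $N_i=1+u_iN_{i-1}$. Put $B=3\alpha(1)/|\gamma|$. We claim that for large $T$ and $0\le i\le s$,
\begin{equation}\label{eq:induction}
\alpha(N_i)\le B|\gamma(N_i)|,\qquad|\gamma(N_i)|\ge|\gamma|\left(\frac{|\gamma|}2\right)^i\prod_{j=1}^iG(u_j).
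\end{equation}
This is clear for $i=0$. Assume it for some $i<s$, and let $X=G(u_{i+1})|\gamma(N_i)|$. By \eqref{eq:U} we have $X\ge(c/T)^{s}$, so the choice of $s$ gives $\eta=o(1)X$. The right side of \eqref{eq:step2}, for $u=u_{i+1}$ and $N=N_i$, is then $o(1)X$. For large $T$ it is at most $|\gamma|X/2$. It follows that
\[
|\gamma(N_{i+1})|\ge\tfrac12|\gamma|X,\qquad\alpha(N_{i+1})\le\left(\alpha(1)+\tfrac12|\gamma|\right)X\le\tfrac32\alpha(1)X .
\]
These inequalities give \eqref{eq:induction} for $i+1$.

In the same way, \eqref{eq:step1} with $w=1$ now yields
\[
|\hm(u_sN_{s-1})|\ge\tfrac12G(u_s)|\gamma(N_{s-1})|\ge\left(\frac{|\gamma|}2\right)^s\prod_{j=1}^sG(u_j).
\]
Each $N_i$ is coprime to $M$, and each $u_i$ is a product of primes dividing $M$. So the integer $u_sN_{s-1}$ determines $u_s$ and $N_{s-1}$, and by induction it determines all of $u_1,\dots,u_s$. It is at most $(2e^T)^s\le2^{T^2}$. Summing over all tuples and using \eqref{eq:U}, we obtain, for large $T$,
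\[
\sum_{|j|\le2^{T^2}}|\hm(j)|^2\ge(c\log T)^s\ge T^{\frac12\sqrt{\log\log T}}.
\]
This grows faster than any power of $T$. By Corollary \ref{cor:moments}(3), $\dim\mu\ne1$.
\end{proof}

\subsection{The constant is rarely zero}

\begin{proposition}\label{prop:generic}
Suppose $D_m\supseteq\{0,\dots,m-1\}$ for every base $m$. For fixed $(q_m)$, the constant $\gamma$ is an analytic function of the digit laws near any aperiodic choice of them. The positive probability vectors with $\gamma=0$ form a relatively closed set of Lebesgue measure zero.
\end{proposition}

\begin{proof}
Fix $(q_m)$, and allow the $\nu_m$ to be complex vectors whose entries sum to one. Since $\phi_m(0)=1$ and $U_t\ge2^t$, the limit $\Pi_\infty(v)=\lim_t\Pi_t(v)$ exists, uniformly in the bases and locally uniformly in the $\nu_m$. By \eqref{eq:stop}, the formula $g(v)=\E[\Pi_\infty(v);\ m_1\nmid v]$ extends $g(v)$ to an entire function of the digit laws.

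Fix an aperiodic choice of digit laws, let $\rho$ be as in \eqref{eq:omega}, and choose $\delta>0$ with $\rho e^\delta<1$. Throughout a small complex neighbourhood of this choice we have $|\phi_m(y)|\le e^{\delta|y|}$ for $|y|\le1/2$, and $|\phi_m(y)|\le\rho$ for $1/(2M)\le|y|\le1/2$. Along the path of $v$, the value $|y_t|$ is at least halved at every step that is not a jump. Hence $\sum_t|y_t|$ is at most the total number $J$ of jumps, and $|\Pi_\infty(v)|\le(\rho e^\delta)^J$. By \eqref{eq:omega0}, the series $\sum_vg(v)$ converges uniformly on the neighbourhood. So $\gamma$ is analytic there and may be differentiated term by term.

Now start from the uniform laws, fix one base $m$, and move mass $\varepsilon$ from the digit $m-1$ to the digit $0$ in that base. The uniform masks satisfy $\phi^0_{m'}(v/m')=0$ when $m'\nmid v$, so
\[
g(v)=\varepsilon q_m\,(1-e(-v/m))\,\hm(v/m).
\]
At $\varepsilon=0$ we have $\hm(\xi)=(e(\xi)-1)/(2\pi i\xi)$. Therefore
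\begin{equation}\label{eq:derivative}
\frac{d\gamma}{d\varepsilon}\Big|_{\varepsilon=0}=\frac{2imq_m}{\pi}\sum_{v\in\Gamma_+}\frac{\sin^2(\pi v/m)}{v}\ne0 .
\end{equation}
Thus $\gamma\ne0$ for some aperiodic digit laws and, by continuity, for some strictly positive ones. The strictly positive digit laws form a connected open set, so the zeros of $\gamma$ in it have measure zero. This is true for each $(q_m)$, and Fubini's theorem applies. Finally, $\gamma$ is continuous as a function of the whole probability vector, because each $g(v)$ is continuous and the bound \eqref{eq:omega} is locally uniform.
\end{proof}

Theorem \ref{thm:drop} and Proposition \ref{prop:generic} prove Theorem \ref{thm:main}(1).

\section{Measures of Rank at Least Four}\label{sec:high}

In this section all constants depend only on $\B$ and $\kappa$.

\begin{theorem}\label{thm:ac}
Suppose the integer system has rank $k\ge4$. There is $\varepsilon>0$, depending only on $\B$ and $\kappa$, such that $\mu$ has a density in $L^2$ if either of the following conditions holds:
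\begin{enumerate}
\item[(i)] $|\phi_m(y)-\phi_m^0(y)|\le\varepsilon$ for all $m$ and all $y$;
\item[(ii)] $|\phi_m(y)|\le\varepsilon$ for all $m$ and $1/(2M)\le|y|\le1/2$.
\end{enumerate}
\end{theorem}

Condition (i) holds when the digit laws are within $\varepsilon$ of the uniform laws in $\ell^1$. So this theorem implies Theorem \ref{thm:main}(2).

\subsection{Tame masks}

The \emph{weight} of a path of length $t$ is
\[
\prod_{s=1}^tq_{m_s}|\phi_{m_s}(y_s)|^2 .
\]
The weight of a set of paths is the sum of their weights, taken over both bases and states.

\begin{definition}
Let $T\ge1$ be an integer and put $\delta=2M\,2^{-T/2}$. Call a state $y$ \textbf{small} if $\sin^2\pi y\le2^{-T/2}$. The masks are \textbf{$T$-tame} if:
\begin{enumerate}
\item[(T1)] for each $t\le T$, the paths of length $t$ from any given state have weight at most $2$;
\item[(T2)] the paths of length $T$ from any given state that do not end in a small state have weight at most $\delta$;
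\item[(T3)] the one-step jumps from any given small state have weight at most $\delta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:tame}
For each $T$ there is $\varepsilon>0$ such that either of the conditions of Theorem \ref{thm:ac} implies that the masks are $T$-tame.
\end{lemma}

\begin{proof}
If $my'\equiv y\pmod 1$, then $|\phi^0_m(y')|^2\sin^2\pi y'=m^{-2}\sin^2\pi y$. Summing over the $m$ states $y'$ that can follow $y$, we have
\[
\sum_{y'}|\phi^0_m(y')|^2=1,\qquad\sum_{y'}|\phi^0_m(y')|^2\sin^2\pi y'\le\tfrac12\sin^2\pi y,
\]
the first by Parseval's identity. At a jump $|\sin\pi y'|\ge1/m$, so $|\phi_m^0(y')|^2\le\sin^2\pi y$. Using Markov's inequality for (T2), we see that the uniform masks satisfy (T1)--(T3) with the bounds halved. These conditions involve a bounded number of bounded factors, so they persist under (i) if $\varepsilon$ is small.

Under (ii), the one-step jumps from any state have weight at most $M\varepsilon^2$. Hence the paths of length $t\le T$ that contain a jump have weight at most $(1+M\varepsilon^2)^T-1$. The paths without jumps have weight at most $1$, and those of length $T$ end with $|y_T|\le2^{-T-1}$, which is a small state.
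\end{proof}

Fix $\ell\in\mathcal P$. Let $Z_t(y)$ be the weight of the paths of length $t$ from $y$ for which $\ord_\ell y_t\ge0$. On such a path $\ord_\ell y_s\ge0$ for all $s\le t$. The next lemma says that, after a jump, the prime $\ell$ soon appears in the denominator.

\begin{lemma}\label{lem:survive}
Let $A=P+3$ and $C_0=10(2b\lambda)^A$. Suppose $T$ is sufficiently large and the masks are $T$-tame. If $y'$ is reached by a jump from a state $y$ with $\ord_\ell y\ge0$, then for all $t\ge0$,
\begin{equation}\label{eq:c}
Z_t(y')\le C_0T^A\bigl(1+\min(t,\ord_\ell y)\bigr)^{-A}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=b^{-A}/5$. Since $\delta$ decays exponentially in $T$, we may assume that $1/T$, $5\delta$ and $4\delta C_0T^A/\kappa$ are all at most $\zeta$. We prove \eqref{eq:c} by induction on $t$, together with
\begin{align}
Z_t(y)&\le\Prob(\ord_\ell U_t\le\ord_\ell y)+\zeta&&\text{for all small }y,\label{eq:b}\\
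Z_t(y)&\le5&&\text{for all }y.\label{eq:a}
\end{align}
All three are clear for $t=0$. Assume them for all lengths less than $t$.

\smallskip
\noindent\textbf{Proof of \eqref{eq:b}.}
Until its first jump, a path from $y$ passes through the small states $y/U_s$. As $|\phi_m|\le1$, the paths without jumps contribute at most $\Prob(\ord_\ell U_t\le\ord_\ell y)$. Put $X_s=\ord_\ell(y/U_s)$. By (T3) and \eqref{eq:c}, the other paths contribute at most
\[
\delta C_0T^A\sum_{s=0}^{t-1}\E\left[(t-s)^{-A}+(1+X_s)^{-A};\ X_s\ge0\right].
\]
For each integer $j\ge0$, the expected number of $s$ with $X_s=j$ is at most $1/\kappa$. So the sum is at most $4/\kappa$, and \eqref{eq:b} follows.

\smallskip
\noindent\textbf{Proof of \eqref{eq:a}.}
For $t\le T$ use (T1). Otherwise, split the paths according to whether $y_T$ is small. By (T1), (T2) and the induction hypothesis, $Z_t(y)\le2(1+\zeta)+5\delta\le5$.

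\smallskip
\noindent\textbf{Proof of \eqref{eq:c}.}
Let $t_*=\min(t,\lambda^{-1}\ord_\ell y)$ and $t_j=b^jT$. Suppose $t_{j+1}\le t_*$. By Lemma \ref{lem:jump}, any state $y''$ reached from $y'$ in $t_j+T$ steps has the form $(y+a)/u$, where $u$ is a positive integer and
\[
\ord_\ell a<\lambda(t_j+T+1)\le3\lambda t_j\le\ord_\ell y .
\]
Hence $\ord_\ell y''<3\lambda t_j$. Let $s=t_{j+1}-t_j-T$, which is at least $(b-2)t_j$. The variable $\ord_\ell U_s$ dominates a binomial variable with mean $\kappa s\ge6\lambda t_j$. By Chebyshev's inequality, $\Prob(\ord_\ell U_s\le\ord_\ell y'')\le1/T$. So \eqref{eq:b} gives $Z_s(y'')\le2\zeta$ if $y''$ is small, and \eqref{eq:a} gives $Z_s(y'')\le5$ in any case. Applying (T1) and (T2) to the $T$ steps after time $t_j$, we find
\[
Z_{t_{j+1}}(y')\le(4\zeta+5\delta)Z_{t_j}(y')\le b^{-A}Z_{t_j}(y').
\]
Also $Z_{t_0}(y')\le2$. If $t_*\ge T$, take the largest $j$ with $t_j\le t_*$ and use \eqref{eq:a} for the remaining steps. This gives
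\[
Z_t(y')\le10\,b^{-Aj}\le10(bT/t_*)^A .
\]
By \eqref{eq:a}, the bound $10(bT/t_*)^A$ is also valid if $0<t_*<T$. Since $t_*\ge(1+\min(t,\ord_\ell y))/(2\lambda)$ whenever $t_*>0$, we obtain \eqref{eq:c}. If $t_*=0$, then \eqref{eq:c} follows directly from \eqref{eq:a}.
\end{proof}

\subsection{Tame masks imply absolute continuity}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
By Lemma \ref{lem:tame}, we may assume that the masks are $T$-tame, where $T$ is a large constant chosen below. Fix $R\ge1$ and put
\[
F^2=\sum_{n\in\Z,\ |n|\le R}|\hm(n)|^2 .
\]
We will show that $F\le2$. Since $R$ is arbitrary, the image of $\mu$ in $\mathbb R/\Z$ then has a density in $L^2$. As $\mu$ is positive and compactly supported, so does $\mu$.

The function $\Phi(\xi)=|\hm(\xi)|^2\max(0,1-|\xi|/R)$ is the Fourier transform of a non-negative continuous function that is $O(x^{-2})$ at infinity. By Poisson summation, $\sum_n\Phi(y+n)\le\sum_n\Phi(n)$ for every real $y$. Consequently
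\begin{equation}\label{eq:coset}
\sum_{\xi\in y+\Z,\ |\xi|\le R/2}|\hm(\xi)|^2\le2F^2 .
\end{equation}

For an integer $n\ne0$, let $\tau(n)$ be the first $t$ such that $\ord_\ell(n/U_t)<0$ for all $\ell\in\mathcal P$. This stopping time is positive and almost surely finite. For $0<|n|\le R$, formula \eqref{eq:stop} gives $g(n)=\sum_{t\ge1}g_t(n)$, where
\[
g_t(n)=\E\left[\Pi_t(n)\hm(n/U_t);\ m_1\nmid n,\ \tau(n)=t\right].
\]
Put $g_t(n)=0$ for all other integers $n$.

We first bound the $\ell^2$ norm of $g_t$. By Jensen's inequality,
\[
\|g_t\|_2^2\le\E\sum_{0<|n|\le R}1_{\{m_1\nmid n,\ \tau(n)=t\}}\,|\Pi_t(n)|^2\,|\hm(n/U_t)|^2 .
\]
For fixed bases, the residues of $n$ modulo $U_t$ correspond bijectively to the paths of length $t$ from $0$. Both the indicator and $\Pi_t(n)$ depend only on this path. The sum of $|\hm(n/U_t)|^2$ over one residue class is at most $2F^2$, by \eqref{eq:coset}. The paths that occur begin with a jump and have $\ord_\ell y_{t-1}\ge0$ for some $\ell\in\mathcal P$.

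For $t=1$ these paths have weight at most $\delta$, by (T3). For $t\ge2$, apply (T3) to the first step, Lemma \ref{lem:survive} with $y=0$ to the next $t-2$ steps, and (T1) to the last step. This bounds their weight by $2P\delta C_0T^A(t-1)^{-A}$. Hence
\begin{equation}\label{eq:gt}
\|g_t\|_2^2\le C\delta T^At^{-A}F^2 .
\end{equation}

Write $G*f(n)=\sum_{u\in\Gamma_+,\,u\mid n}G(u)f(n/u)$. Suppose $f$ is supported on non-zero integers that all have the same vector of valuations $(\ord_\ell n)_{\ell\in\mathcal P}$. Then the dilates of its support by distinct $u\in\Gamma_+$ are disjoint, and so $\|G*f\|_2=\|G\|_2\|f\|_2$. Here $\|G\|_2\le C$ by Lemma \ref{lem:green}(2). This is the only place where we use $k\ge4$.

If $g_t(n)\ne0$, then $0\le\ord_\ell n<\lambda t$ for all $\ell\in\mathcal P$. So $g_t$ is a sum of at most $(\lambda t)^P$ such functions $f$, with disjoint supports. The Cauchy--Schwarz inequality gives $\|G*g_t\|_2\le Ct^{P/2}\|g_t\|_2$. Combining this with \eqref{eq:renewal} and \eqref{eq:gt}, and recalling that $A=P+3$, we obtain
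\[
F\le1+\sum_{t\ge1}\|G*g_t\|_2\le1+C(\delta T^A)^{1/2}F\sum_{t\ge1}t^{-3/2}.
\]
The constant $C$ does not depend on $T$ or $R$, and $\delta T^A\to0$ as $T\to\infty$. For large $T$ we therefore have $F\le1+F/2$. As $F$ is finite, $F\le2$.
\end{proof}

\begin{remark}
For every probability vector in Theorem \ref{thm:main}(2) we have $h=\chi$, since $1=\dim\mu\le h/\chi\le1$. Thus the critical case of the dimension formula can occupy an open set of probabilities for a fixed IFS. Near a vertex of the simplex of probabilities, \eqref{eq:simdim} gives $\dim\mu<1$. So in rank at least four, both the absolutely continuous phase and the singular phase have non-empty interior.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{A biased binary digit}

Suppose $2\in\B$ and fix the probabilities $q_m$ of the bases. Let the digits $0$ and $1$ in base $2$ have probabilities $\frac12+\varepsilon$ and $\frac12-\varepsilon$, and let the other digit laws be uniform. Denote the self-similar measure by $\mu_\varepsilon$. For $\varepsilon\ne0$, the law of large numbers shows that $\mu_\varepsilon$, conditioned on the sequence of bases, is almost surely singular. The issue is whether averaging over the bases hides the bias.

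\begin{example}
Let $\B$ be $\{2,3\}$, $\{2,3,5\}$ or $\{2,3,4,5,6\}$. The rank is at most three. By \eqref{eq:derivative}, $\gamma$ is a non-constant analytic function of $\varepsilon\in(-\frac12,\frac12)$. Hence $\dim\mu_\varepsilon<1$ for all $\varepsilon$ outside a set with no accumulation point in that interval. In particular, this holds for all sufficiently small $\varepsilon\ne0$.
\end{example}

\begin{example}
Let $\B=\{2,3,5,7\}$, which gives an IFS of seventeen maps. By Theorem \ref{thm:ac}(i), $\mu_\varepsilon$ has a density in $L^2$ for all sufficiently small $\varepsilon$.
\end{example}

\subsection{Binomial digits}

Our last example shows that in low rank no amount of overlap removes the dimension drop.

\begin{example}
Suppose some base is at least $3$, and fix the $q_m$. In every base take the digits $-n,\dots,n$, with $\nu_m(a)=4^{-n}\binom{2n}{n+a}$. These laws are aperiodic and $\phi_m(y)=\cos^{2n}\pi y\ge0$. Hence $\hm\ge0$ and $g\ge0$. For a base $m\ge3$, both $\phi_m(1/m)$ and $\hm(1/m)=\E\,\Pi_\infty(1/m)$ are positive, so $\gamma\ge g(1)>0$.

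If $k\le3$, Theorem \ref{thm:drop} gives $\dim\mu<1$ for every $n\ge1$. If $k\ge4$, Theorem \ref{thm:ac}(ii) shows that $\mu$ has a density in $L^2$ for all large $n$.
\end{example}

\begin{remark}
We have not described the exceptional probabilities in Theorem \ref{thm:main}(1), which include the uniform laws. For arbitrary digit sets we have only the criterion of Theorem \ref{thm:drop}. Theorem \ref{thm:weak} applies to all the systems of Example \ref{ex:pisot}, but we do not know whether the threshold at rank four persists when $F\ne\mathbb Q$.
\end{remark}

\end{document}
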